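\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{definition}[equation]{Definition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{theorem}[equation]{Theorem}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\x}{{\bf x}}
\newcommand{\vol}{\operatorname{vol}}
\numberwithin{equation}{section}

\title[Thue inequalities with factors of higher degree]{An asymptotic formula for Thue inequalities with factors of higher degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an asymptotic formula for the number of integer solutions of $|F(\x)|\le m$, where $F$ is a form in any number of variables whose irreducible factors have arbitrary degrees and are not too concentrated along any subvariety. This extends the formulas of Mahler for binary forms and of Thunder for decomposable forms. For products of forms of equal degree in general position, our conditions on the number of factors are sharp.
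\end{abstract}

\maketitle

\section{Introduction}

A classical problem in Diophantine approximation is to count the integer points at which a form takes small values. Let $F\in\Z[x_1,\ldots,x_n]$, $n\ge2$, be a form of degree $D\ge1$, and put
$$N_F(m):=\#\{\x\in\Z^n:|F(\x)|\le m\},\qquad V_F:=\vol\{\x\in\R^n:|F(\x)|\le1\}.$$
The real solutions of $|F(\x)|\le m$ fill a region of volume $V_Fm^{n/D}$. This region is usually unbounded, so it is not clear that its volume approximates $N_F(m)$. For binary forms Thue proved that $N_F(m)$ is finite, and Mahler found its growth.

\vskip0.2cm
\noindent
\textbf{Theorem A} (Mahler \cite{Ma}). {\it If $F$ is a binary form of degree $D\ge3$, irreducible over $\Q$, then
$$N_F(m)=V_Fm^{2/D}+O\bigl(m^{1/(D-1)}\bigr).$$}

A form is called decomposable if it is a product of linear forms over $\overline\Q$. Ramachandra \cite{Ra} extended Theorem A to certain norm forms, and Thunder treated all decomposable forms of \emph{finite type}, that is, those whose restriction to every nonzero rational subspace has finite volume.

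\vskip0.2cm
\noindent
\textbf{Theorem B} (Thunder \cite{Th}). {\it If $F$ is decomposable and of finite type, then there is a number $a$ with $1\le a<D/n$ such that
$$N_F(m)=V_Fm^{n/D}+O\bigl(m^{(n-1)/(D-a)}(1+\log m)^{n-2}\bigr).$$
If any $n$ of the linear factors are independent, one may take $a=1$.}

\vskip0.2cm
The proof uses the linearity of the factors twice. Schmidt's subspace theorem controls the very large solutions, and the other solutions are covered by parallelepipeds, in which the geometry of numbers applies. The first of these tools is now available in higher degree. We write $|\x|$ for the maximum norm.

\vskip0.2cm
\noindent
\textbf{Theorem C} (Corvaja--Zannier \cite{CZ}, Evertse--Ferretti \cite{EF2}). {\it Let $P_1,\ldots,P_n\in\overline\Q[x_1,\ldots,x_n]$ be forms of degree $d$ with no common zero in $\P^{n-1}(\C)$, and let $\epsilon>0$. Then there is a nonzero form $R_0\in\Z[x_1,\ldots,x_n]$ such that
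$$\prod_{k=1}^n|P_k(\x)|^{1/d}\ge|\x|^{-\epsilon}$$
for all nonzero $\x\in\Z^n$ with $R_0(\x)\ne0$.}

\vskip0.2cm
Suppose that $F$ is a product of $q$ forms of degree $d$ \emph{in general position}, meaning that no $n$ of them have a common zero in $\P^{n-1}(\C)$. If $q\ge n+1$, Theorem C shows that $|F(\x)|\le m$ has only finitely many solutions outside a fixed hypersurface. If $q\ge2n-1$, there are only finitely many with $F(\x)\neq0$, by a theorem of Noguchi and Winkelmann \cite{NW}. So the counting problem makes sense for these forms. However, Theorem C allows solutions of size about $m^{1/(D-nd)}$, far beyond the typical size $m^{1/D}$. In the range between the two, the region consists of curved cusps, which become much thinner than the mesh of the lattice. As far as we know, no analogue of Theorem B has been obtained in this situation.

We will prove such an analogue. The position of the factors is measured as follows.

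\begin{definition}{\rm Write $F=cQ_1^{e_1}\cdots Q_q^{e_q}$, where the $Q_j$ are pairwise non-proportional irreducible forms over $\overline\Q$, and put $w_j:=e_j\deg Q_j$. We define
$$a(F):=\max_W\ \frac{1}{\operatorname{codim}W}\sum_{j:\ W\subset\{Q_j=0\}}w_j,$$
where $W$ runs over the nonempty proper irreducible subvarieties of $\P^{n-1}(\C)$.}
\end{definition}

This is modelled on the number $a$ in \cite{Th}. It is a weighted form of the distributive constant of Quang \cite{Q2}, and the same ratio occurs in the work of Heier and Levin \cite{HL}. Our result is the following.

\vskip0.2cm
\noindent
\textbf{Main Theorem.} {\it Let $F\in\Z[x_1,\ldots,x_n]$, $n\ge 2$, be a form of degree $D$ with $a:=a(F)<D/n$. Then $V_F$ is finite, and the following hold for all $\epsilon>0$ and $m\ge1$, with implied constants depending only on $F$ and $\epsilon$.

{\rm (a)} For every $T\ge m^{1/(D-a)}$,
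$$\#\{\x\in\Z^n:|\x|\le T,\ 0<|F(\x)|\le m\}=V_Fm^{n/D}+O\bigl(m^{\frac{n-1}{D-a}}T^\epsilon\bigr).$$

{\rm (b)} There is a nonzero form $R\in\Z[x_1,\ldots,x_n]$, depending only on $F$, such that
$$\#\{\x\in\Z^n:R(\x)\ne0,\ |F(\x)|\le m\}=V_Fm^{n/D}+O\bigl(m^{\frac{n-1}{D-a}+\epsilon}\bigr).$$

{\rm (c)} Suppose that for any two points of $\P^{n-1}(\C)$, some $Q_j$ vanishes at neither of them. Then {\rm (b)} holds with $R=F$.}

\vskip0.2cm
The hypothesis $a<D/n$ says exactly that $\frac{n-1}{D-a}<\frac nD$, so (b) and (c) give a power saving.

\vskip0.2cm
\noindent
\textbf{Corollary.} {\it Let $F\in\Z[x_1,\ldots,x_n]$ be a product of $q$ forms of degree $d$ over $\overline\Q$ in general position. If $q\ge n+1$, then the number of integer solutions of $|F(\x)|\le m$ outside a suitable fixed hypersurface is
$$V_Fm^{\frac{n}{qd}}+O\bigl(m^{\frac{n-1}{(q-1)d}+\epsilon}\bigr).$$
If $q\ge2n-1$, the same formula counts all integer solutions of $0<|F(\x)|\le m$.}

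\vskip0.2cm
Indeed, at most $k$ of the $q$ forms vanish on a subvariety of codimension $k$. Hence $a(F)\le d$, and two points lie on at most $2n-2$ of the hypersurfaces. The corollary applies, for instance, to the norm of a general form of degree $d$ with integral coefficients in a number field of degree $q$. For $d=1$ the exponents are those of Theorems A and B.

Both bounds on $q$ are sharp. The form $(x_1\cdots x_n)^d$ has infinite volume. For $q=2n-2$, take $F=\prod_{i=1}^{n-1}(L_iL_i')^d$, where $L_i=x_1+\sqrt2x_2+\ell_i(x_3,\ldots,x_n)$, the $\ell_i$ are general linear forms over $\Z[\sqrt2]$, and $L_i'$ is the conjugate of $L_i$. Pell's equation then gives infinitely many solutions of $F(\x)=1$.

The main new tool is Lemma \ref{det}, which takes the place of the geometry of numbers. It attaches to an arbitrary finite set of integer points a nonzero interpolation determinant with a large divisor. Part (a) is deduced from it without the subspace theorem. We note that the constants in (b) and (c) are ineffective, and that we do not extend Thunder's upper bound $N_F(m)\ll m^{n/D}$ with a constant independent of the coefficients.

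\section{Some auxiliary results}

We first state two known theorems. The first is a case of Davenport's lemma.

\begin{theorem}[see \cite{Da}]\label{dav}
For $X\ge1$ and $m>0$, the number of integer points in $\{\x\in\R^n:|\x|\le X,\ |F(\x)|\le m\}$ differs from the volume of this set by $O(X^{n-1})$. The implied constant depends only on $n$ and $D$.
\end{theorem}

We will combine this with the fact that a fixed nonzero polynomial has $O(X^{n-1})$ integer zeros with $|\x|\le X$. The second theorem is Schmidt's subspace theorem at the archimedean places.

\begin{theorem}[{see \cite[Chapter 7]{BG}}]\label{sst}
Let $K$ be a number field with ring of integers $O_K$, let $\mathcal L$ be a finite set of nonzero linear forms over $K$ in $M\ge2$ variables, and let $\epsilon>0$. Then for all ${\bf y}\in O_K^M$ outside finitely many proper subspaces,
$$\sum_{\sigma:K\to\C}\ \max_{\mathcal B}\sum_{L\in\mathcal B}\log\frac{|\sigma({\bf y})|}{|\sigma(L({\bf y}))|}\le(M+\epsilon)\sum_{\sigma:K\to\C}\log|\sigma({\bf y})|+O(1),$$
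where $\mathcal B$ runs over the sets of $M$ linearly independent forms in $\mathcal L$.
\end{theorem}

Let $Y\subset\C^n$ be an irreducible affine variety. Its degree is that of its closure $\overline Y\subset\P^n$, and $Y_\infty\subset\P^{n-1}$ is the part of $\overline Y$ at infinity. We denote by $\C[Y]_{\le u}$ the space of restrictions to $Y$ of polynomials of degree at most $u$, and by $H_Y(u)$ its dimension. We write $\xi_+=\max\{\xi,0\}$.

\begin{lemma}\label{free}
Let $Y$ have dimension $r\ge1$ and degree $e$. Let $P_1,\ldots,P_r$ be forms of degree $d$ with no common zero on $Y_\infty$, and put $\rho=d^re$. Then there are monomials $b_1,\ldots,b_\rho$ of degree less than $\rho$ such that the products $b_kP_1^{\alpha_1}\cdots P_r^{\alpha_r}$ are linearly independent on $Y$. Moreover, for all integers $u\ge0$,
\begin{equation}\label{hilb}
\frac{e}{r!}(u-e)_+^r\le H_Y(u)\le\frac{e}{r!}(u+r)^r.
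\end{equation}
\end{lemma}

\begin{proof}
Let $z$ be the homogenizing variable. The forms $z,P_1,\ldots,P_r$ have no common zero on $\overline Y$. So they generate a polynomial ring $A$ over which the homogeneous coordinate ring of $\overline Y$ is finite. Comparison of Hilbert series shows that the extension of fraction fields has degree $\rho$.

This extension is generated by $x_1,\ldots,x_n$. The span of the monomials of degree at most $k$ grows strictly with $k$ until it is the whole field. Hence there is a basis $b_1,\ldots,b_\rho$ of monomials of degree less than $\rho$. A linear relation on $Y$ among the products would homogenize to a relation among the $b_k$ over $A$. This proves the first assertion.

Taking general linear forms for the $P_i$ gives the lower bound in (\ref{hilb}). The upper bound follows from Chardin's inequality $H_Y(u)\le e\binom{u+r}{r}$ (see \cite{Ch}).
\end{proof}

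The next lemma is a discrete version of the Brunn--Minkowski inequality for Newton--Okounkov bodies (compare \cite{KK}).

\begin{lemma}\label{bm}
Let $Y$ have dimension $r\ge1$, and let $W\subset\C[Y]$ be a nonzero finite-dimensional subspace. For an integer $k\ge0$, let $W'$ be the span of $W\cdot\C[Y]_{\le k+r}$. Then
$$(\dim W')^{1/r}\ge(\dim W)^{1/r}+H_Y(k)^{1/r}.$$
\end{lemma}

\begin{proof}
At a smooth point of $Y$, choose local coordinates $z_1,\ldots,z_r$ which are polynomials of degree one. For $f\ne0$, let $\nu(f)\in\Z^r$ be the lexicographically least exponent in the Taylor series of $f$. Then $\nu(fg)=\nu(f)+\nu(g)$, and the number of values of $\nu$ on a finite-dimensional space equals the dimension of that space.

Let $A$ and $A'$ be the sets of values on $W$ and on $\C[Y]_{\le k}$. The values on $W'$ include $A+A'+\{0,1\}^r$. The cardinality of this set is the volume of $(A+[0,1]^r)+(A'+[0,1]^r)$, so the Brunn--Minkowski inequality gives the result.
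\end{proof}

From now on $F$ is as in the Main Theorem. Let $K\subset\C$ be a Galois number field of degree $g$ over which the $Q_j$ are defined, and scale the $Q_j$ to have coefficients in $O_K$. Let $d$ be a common multiple of their degrees, and put $G_j:=Q_j^{d/\deg Q_j}$. Then
\begin{equation}\label{prod}
|F(\x)|=c'\prod_{j=1}^q|G_j(\x)|^{w_j/d},\qquad\sum_{j=1}^qw_j=D,
\end{equation}
with a constant $c'>0$. Each $\sigma\in\operatorname{Gal}(K/\Q)$ sends $G_j$ to a constant multiple of some $G_{\sigma(j)}$, and $w_{\sigma(j)}=w_j$. The $G_j$ have no common zero in $\P^{n-1}$, since a common zero would give $a\ge D/(n-1)$.

We give the empty subset of $\P^{n-1}$ dimension $-1$ and codimension $n$. For ${\bf t}=(t_1,\ldots,t_q)\in\R_{>0}^q$ and $1\le k\le n$, let $s_k({\bf t})$ be the least $s$ such that the forms $G_j$ with $t_j\le s$ have a common zero set of codimension at least $k$. Each $s_k({\bf t})$ is one of the $t_j$, and
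$$\min_jt_j=s_1({\bf t})\le\cdots\le s_n({\bf t}).$$

Part (i) of the following lemma is Quang's method of replacing hypersurfaces \cite[Lemma 3.1]{Q1}. Estimates of the type (ii) appear in \cite{Q2,HL}.

\begin{lemma}\label{rep}
Write $s_k=s_k({\bf t})$.

{\rm (i)} Let $Z\subset\P^{n-1}$ be a closed set of dimension $r-1\ge0$. There are forms $P_1,\ldots,P_r$ with no common zero on $Z$ such that $P_i$ is a $\Z$-linear combination of the $G_j$ with $t_j\le s_{n-r+i}$.

{\rm (ii)} We have $\prod_{j=1}^qt_j^{w_j}\ge(s_1\cdots s_n)^a\,s_n^{D-na}$.
\end{lemma}

\begin{proof}
(i) Suppose that $Z\cap\{P_1=\cdots=P_{i-1}=0\}$ has dimension at most $r-i$. The $G_j$ with $t_j\le s_{n-r+i}$ have a common zero set of dimension at most $r-i-1$. So a general integral combination $P_i$ of them vanishes identically on no component of dimension $r-i$. After $r$ steps the intersection is empty.

(ii) Consider the two measures of total mass $D$
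$$\mu=\sum_jw_j\delta_{t_j},\qquad\mu'=a\sum_{k=1}^n\delta_{s_k}+(D-na)\delta_{s_n}.$$
If $s_k\le s<s_{k+1}$, the $G_j$ with $t_j\le s$ all vanish on an irreducible variety of codimension $k$. Hence $\mu((0,s])\le ka=\mu'((0,s])$. The inequality $\mu((0,s])\le\mu'((0,s])$ is clear for $s<s_1$ and for $s\ge s_n$. Therefore $\int\log s\,d\mu\ge\int\log s\,d\mu'$, which is the assertion.
\end{proof}

We now deduce an affine version of the lower bound of Evertse and Ferretti for Hilbert weights (see \cite[Theorem 4.1]{EF1} and \cite[Lemma 5.1]{EF2}). By a \emph{$G$-monomial} we mean an expression $f=\x^\beta G_1^{\alpha_1}\cdots G_q^{\alpha_q}$. For $B\ge2$ and ${\bf t}\in[B^{-1},B]^q$ we define its size by
$$\|f\|_{B,{\bf t}}:=B^{\beta_1+\cdots+\beta_n}\prod_{j=1}^qt_j^{d\alpha_j}.$$

\begin{lemma}\label{weight}
For every $\epsilon>0$ there is a function $\varphi:\N\to\N$, depending only on $n,d,\epsilon$, with the following property. Let $Y\subset\C^n$ be irreducible of dimension $r\ge1$, let $u\ge\varphi(\deg Y)$, and put $M=H_Y(u)$. For all $B\ge2$ and ${\bf t}\in[B^{-1},B]^q$, the space $\C[Y]_{\le u}$ has a basis of $G$-monomials $f_1,\ldots,f_M$ of degree at most $u$ with
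$$\prod_{k=1}^M\|f_k\|_{B,{\bf t}}\le\bigl(B^\epsilon s_{n-r+1}({\bf t})\cdots s_n({\bf t})\bigr)^{Mu/(r+1)}.$$
\end{lemma}

\begin{proof}
In this proof the implied constants depend only on $n,d,\deg Y$, and $u$ is large in terms of these. Take $P_1,\ldots,P_r$ from Lemma \ref{rep}(i) with $Z=Y_\infty$, and take $b_1,\ldots,b_\rho$ from Lemma \ref{free}. Put $v=\lfloor(u-\rho)/d\rfloor$. The products $b_kP_1^{\alpha_1}\cdots P_r^{\alpha_r}$ with $\sum\alpha_i\le v$ are independent elements of $\C[Y]_{\le u}$. By (\ref{hilb}), their number is
$$M'=\rho\binom{v+r}{r}=M+O(M/u).$$
Complete them to a basis with $O(M/u)$ monomials in $\x$ of degree at most $u$.

Over the whole basis, the monomial factors in $\x$ have total degree $O(M)$. For each $i$, the numbers $d\alpha_i$ add up to
$$\frac{dM'v}{r+1}=\frac{Mu}{r+1}+O(M).$$
Now expand each $P_i$ in terms of the $G_j$ with $t_j\le s_{n-r+i}({\bf t})$. By multilinearity of the exterior product, we can select one $G$-monomial from the expansion of each basis element and still have a basis. Since $B^{-1}\le s_k({\bf t})\le B$, the product of their sizes is at most
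$$B^{O(M)}\bigl(s_{n-r+1}({\bf t})\cdots s_n({\bf t})\bigr)^{Mu/(r+1)}.$$
For large $u$ this gives the lemma.
\end{proof}

\section{Proof of Main Theorem}

We begin with the lemma on determinants, which does not involve $F$. Interpolation determinants were used to count integer points by Bombieri and Pila \cite{BP}. Their divisibility at congruent points was exploited by Heath-Brown \cite{HB} and, with many primes at once, by Salberger \cite{Sa}. Here the points in a residue class are allowed to lie on a smaller variety, which changes with the class and the modulus. The point-by-point count of vanishing conditions in Step 3 is similar to that of Tidor, Yu and Zhao \cite{TYZ}.

\begin{lemma}\label{det}
Let $0<\epsilon<1$ and $\varphi:\N\to\N$. There is a constant $C=C(n,\epsilon,\varphi)$ with the following property. Let $B\ge2$, and let $\Sigma\subset\Z^n\cap[-B,B]^n$ have more than $C$ elements. Then there are an irreducible variety $Y\subset\C^n$ of dimension $r\ge1$, a positive integer $u$ with $\varphi(\deg Y)\le u\le C$, and points $\x_1,\ldots,\x_M\in\Sigma\cap Y$, where $M=H_Y(u)$, such that:

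{\rm (i)} evaluation at $\x_1,\ldots,\x_M$ is an isomorphism $\C[Y]_{\le u}\to\C^M$;

{\rm (ii)} there is a positive integer
$$E\ge\bigl(C^{-1}B^{-\epsilon}\,\#\Sigma\bigr)^{Mu/(r+1)}$$
which divides $\det(f_k(\x_h))_{k,h}$ for all polynomials $f_1,\ldots,f_M$ whose coefficients are algebraic integers.
\end{lemma}

\begin{proof}
The implied constants in this proof depend only on $n,\epsilon,\varphi$. Put $\eta=\epsilon/(2n)$ and $L=\lceil2/\eta\rceil$. By Bertrand's postulate there are primes $p_1,\ldots,p_L$ with
$$2^{l-1}B^\eta<p_l\le2^lB^\eta.$$
For $0\le l\le L$, a \emph{cell of level $l$} is a residue class of $\Z^n$ modulo $p_1\cdots p_l$. The only cell of level $0$ is $\Z^n$. Since $p_1\cdots p_L>2B$, a cell of level $L$ contains at most one point of $\Sigma$.

By (\ref{hilb}), for each integer $\Delta\ge1$ we can fix a positive integer $u=u(\Delta)\ge\max_{e\le\Delta}\varphi(e)$ such that
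\begin{equation}\label{choiceu}
\sum_{v=0}^{u-1}H_Y(v)-(n+\Delta+1)H_Y(u)\ge\Bigl(1-\frac1L\Bigr)\frac{uH_Y(u)}{r+1}
\end{equation}
for every irreducible $Y\subset\C^n$ of dimension $r\ge1$ and degree at most $\Delta$.

\vskip0.1cm
\emph{Step 1: choice of the varieties.} A \emph{framing with bound $\Delta$} of a nonempty set $\Sigma'\subset\Sigma$ consists of integers $r_0,\ldots,r_L\ge0$ and, for each cell $\mathcal C$ of level $l$ which meets $\Sigma'$, an irreducible variety $Y_{\mathcal C}\supset\Sigma'\cap\mathcal C$ of dimension $r_l$ and degree at most $\Delta$. We start with $\Sigma'=\Sigma$, $Y_{\mathcal C}=\C^n$ and $\Delta=1$.

Given a framing, put $u=u(\Delta)$. Call a subset of $Y_{\mathcal C}$ \emph{$u$-dense} if every polynomial of degree at most $u$ which vanishes on it vanishes on $Y_{\mathcal C}$. We prune $\Sigma'$ as follows. As long as there is a cell $\mathcal C$ whose remaining points form a nonempty set that is not $u$-dense in $Y_{\mathcal C}$, we delete all these points. Each cell is used at most once.

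Suppose that every point is deleted. Then for some $l$, at least $\#\Sigma'/(L+1)$ points are deleted through cells of level $l$. The points deleted through such a cell $\mathcal C$ lie in the intersection of $Y_{\mathcal C}$ with a hypersurface of degree at most $u$ not containing it. This intersection has at most $u\Delta$ components, each of dimension $r_l-1$ and degree at most $u\Delta$. In each of these cells we choose a component containing the most deleted points, and keep only those points. At the other levels we keep the old varieties. We obtain a set of at least $\#\Sigma'/((L+1)u\Delta)$ points, with a framing of bound $u\Delta$ in which $\sum r_l$ has dropped by one. Then we start again.

This can happen at most $n(L+1)$ times. So we arrive at a framed set $\Sigma'$ with
$$\#\Sigma'\gg\#\Sigma,\qquad\Delta\ll1,\qquad u=u(\Delta)\ll1,$$
for which the pruning leaves a nonempty set $\Sigma^*$. For every cell $\mathcal C$, the set $\Sigma^*\cap\mathcal C$ is empty or $u$-dense in $Y_{\mathcal C}$. Let $Y$ be the variety of the cell of level $0$, and let $r=r_0$. If $C$ is large, then $\Sigma'$ has more than one point, so $r\ge1$.

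\vskip0.1cm
\emph{Step 2: the size of $\Sigma$.} Let $p$ be a prime, and take integer points of $Y_{\mathcal C}$ which are distinct modulo $p$. To each such point ${\bf c}$ attach the polynomial $\prod_i(1-(x_i-c_i)^{p-1})$. The matrix of values of these polynomials at the points is the identity modulo $p$. So the number of points is at most $H_{Y_{\mathcal C}}(n(p-1))\ll p^{\dim Y_{\mathcal C}}$.

Thus, within a cell of level $l-1$, the set $\Sigma'$ meets $O(p_l^{r_{l-1}})$ cells of level $l$. Put $\Pi=\prod_{l=1}^Lp_l^{r_l}$. Since $p_l\asymp B^\eta$ for all $l$, we get
$$\#\Sigma\ll\prod_{l=1}^Lp_l^{r_{l-1}}\ll B^{\epsilon/2}\,\Pi,\qquad\Pi^{1/L}\ll B^{\epsilon/2}.$$
Hence
\begin{equation}\label{size}
\Pi^{1-1/L}\gg B^{-\epsilon}\,\#\Sigma.
\end{equation}

\vskip0.1cm
\emph{Step 3: choice of the points.} Any two cells are nested or disjoint, so we can order $\Sigma^*$ in such a way that every $\Sigma^*\cap\mathcal C$ is an interval. For $\x\in\Sigma^*$, let $\delta(\x)$ be the least degree of a polynomial which vanishes at all earlier points but not at $\x$.

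Let $\mathcal C$ be a cell meeting $\Sigma^*$, and let $0\le v\le u$. Let $W_{\mathcal C}(v)\subset\C[Y_{\mathcal C}]$ be the image of the space of polynomials of degree at most $v$ which vanish at all points of $\Sigma^*$ preceding $\Sigma^*\cap\mathcal C$. By $u$-density, an element of $W_{\mathcal C}(v)$ is determined by its values on $\Sigma^*\cap\mathcal C$. Imposing vanishing at these points one after another, we find
$$\dim W_{\mathcal C}(v)=M_{\mathcal C}(v):=\#\{\x\in\Sigma^*\cap\mathcal C:\delta(\x)\le v\}.$$
For the cell of level $0$ this number is $H_Y(v)$. Therefore, for each $l$,
\begin{equation}\label{sum}
\sum_{\mathcal C\text{ of level }l}M_{\mathcal C}(v)=H_Y(v)\qquad(0\le v\le u).
\end{equation}
Let $\x_1,\ldots,\x_M$ be the points with $\delta(\x)\le u$, so that $M=H_Y(u)$. The polynomials defining the numbers $\delta(\x_h)$ have a triangular matrix of values at these points, with nonzero diagonal. This proves (i).

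\vskip0.1cm
\emph{Step 4: divisibility.} Fix $1\le l\le L$, and write $p=p_l$ and $i=r_l$. For a cell $\mathcal C$ of level $l$ meeting $\Sigma^*$, put
$$M_{\mathcal C}=M_{\mathcal C}(u),\qquad\gamma_{\mathcal C}=\sum_{k\ge0}\bigl(M_{\mathcal C}-H_{Y_{\mathcal C}}(k)\bigr)_+.$$
Consider a minor of order $M_{\mathcal C}$ of the matrix $(f_k(\x_h))$, formed with the columns for which $\x_h\in\mathcal C$. Expand the $f_k$ in the monomials $(\x-{\bf c})^\alpha$, where ${\bf c}\in\mathcal C$. By the Cauchy--Binet formula, the minor is a combination, with algebraic integer coefficients, of determinants formed from $M_{\mathcal C}$ such monomials.

Such a determinant vanishes unless its monomials are independent on $Y_{\mathcal C}$. In that case at most $H_{Y_{\mathcal C}}(k)$ of them have degree at most $k$, so their degrees add up to at least $\gamma_{\mathcal C}$. Since $\x_h\equiv{\bf c}\pmod p$, the minor is divisible by $p^{\gamma_{\mathcal C}}$. By Laplace expansion, $\det(f_k(\x_h))$ is divisible by $p^{\gamma_l}$, where $\gamma_l=\sum_{\mathcal C}\gamma_{\mathcal C}$. We claim that
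\begin{equation}\label{gamma}
\gamma_l\ge r_l\Bigl(1-\frac1L\Bigr)\frac{Mu}{r+1}.
\end{equation}

We may assume $i\ge1$. Fix $\mathcal C$, put $e=\deg Y_{\mathcal C}$ and $k_0=n+\Delta$, and define $y\ge0$ by $M_{\mathcal C}=ey^i/i!$. The upper bound in (\ref{hilb}) gives
\begin{equation}\label{g1}
\gamma_{\mathcal C}\ge\int_i^\infty\Bigl(M_{\mathcal C}-\frac{e\xi^i}{i!}\Bigr)_+d\xi\ge iM_{\mathcal C}\Bigl(\frac{y}{i+1}-1\Bigr).
\end{equation}
On the other hand, $W_{\mathcal C}(u-k)\cdot\C[Y_{\mathcal C}]_{\le k}\subset W_{\mathcal C}(u)$. If $k_0<k\le u$ and $W_{\mathcal C}(u-k)\ne0$, then Lemma \ref{bm} and the lower bound in (\ref{hilb}) give
$$M_{\mathcal C}(u-k)^{1/i}\le M_{\mathcal C}^{1/i}-H_{Y_{\mathcal C}}(k-i)^{1/i}\le(e/i!)^{1/i}\,(y-k+k_0).$$
For $k\le k_0$ we use $M_{\mathcal C}(u-k)\le M_{\mathcal C}$. Summing over $1\le k\le u$, we obtain
\begin{equation}\label{g2}
\sum_{v=0}^{u-1}M_{\mathcal C}(v)\le k_0M_{\mathcal C}+\frac e{i!}\int_0^y\xi^i\,d\xi=M_{\mathcal C}\Bigl(k_0+\frac y{i+1}\Bigr).
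\end{equation}
By (\ref{g1}) and (\ref{g2}),
$$\gamma_{\mathcal C}\ge i\Bigl(\sum_{v=0}^{u-1}M_{\mathcal C}(v)-(k_0+1)M_{\mathcal C}\Bigr).$$
We sum this over $\mathcal C$ and apply (\ref{sum}) and (\ref{choiceu}). This proves (\ref{gamma}).

The primes $p_l$ are distinct, so $E=\prod_lp_l^{\gamma_l}$ divides the determinant. The bound in (ii) follows from (\ref{gamma}) and (\ref{size}).
\end{proof}

From here on, implied constants may depend on $F$ and $\epsilon$. We next count the solutions in the cusps.

\begin{lemma}\label{shell}
For $X\ge2$, $m\ge1$ and $\epsilon>0$, the number of $\x\in\Z^n$ with $X/2<|\x|\le X$ and $0<|F(\x)|\le m$ is
$$\ll X^\epsilon\Bigl(m^{1/a}X^{n-D/a}+m^{\frac{n-1}{D-a}}\Bigr).$$
\end{lemma}

\begin{proof}
We may assume $\epsilon<1$. For each such $\x$, the number $G_j(\x)$ is a nonzero algebraic integer. Taking its norm, we get
\begin{equation}\label{norm}
\prod_{\sigma\in\operatorname{Gal}(K/\Q)}|G_{\sigma(j)}(\x)|\gg1.
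\end{equation}
Hence $X^{1-g}\ll|G_j(\x)|^{1/d}\ll X$. Let $t_j$ be the power of $2$ with $t_j/2<|G_j(\x)|^{1/d}\le t_j$. Then ${\bf t}\in[B^{-1},B]^q$ and $|\x|\le B$, where $B=c_0X^g$ for a suitable constant $c_0$. There are $O((\log X)^q)$ possibilities for ${\bf t}$. We fix one which occurs, and let $\Sigma$ be the corresponding set of solutions.

Write $s_k=s_k({\bf t})$. By (\ref{prod}), $\prod t_j^{w_j}\ll m$. The $G_j$ with $t_j\le s_n$ have no common zero, so $s_n\gg X$. Lemma \ref{rep}(ii) now gives
\begin{equation}\label{b1}
s_1\cdots s_n\ll m^{1/a}X^{n-D/a}.
\end{equation}

We also need the Galois average $\overline{\bf t}\in[B^{-1},B]^q$, defined by
$$\overline t_j=\Bigl(\prod_\sigma t_{\sigma(j)}\Bigr)^{1/g}.$$
Put $\overline s_k=s_k(\overline{\bf t})$. By (\ref{norm}), $\overline s_k\gg1$ for all $k$. Since $w_{\sigma(j)}=w_j$, we have $\prod\overline t_j^{\,w_j}=\prod t_j^{w_j}\ll m$. So Lemma \ref{rep}(ii) gives
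$$m\gg(\overline s_2\cdots\overline s_n)^a\,\overline s_n^{\,D-na}\ge(\overline s_2\cdots\overline s_n)^{\frac{D-a}{n-1}}.$$
Therefore
\begin{equation}\label{b2}
\overline s_{n-r+1}\cdots\overline s_n\ll m^{\frac{n-1}{D-a}}\qquad(1\le r\le n-1).
\end{equation}

Take $\varphi$ from Lemma \ref{weight} and $C$ from Lemma \ref{det}. We may assume that $\#\Sigma>C$. Let $Y,r,u,M,\x_1,\ldots,\x_M$ and $E$ be given by Lemma \ref{det}. Note that $u$ and $M$ are bounded.

\emph{Case 1: $r=n$.} Then $Y=\C^n$. Let $f_1,\ldots,f_M$ be the basis given by Lemma \ref{weight} for ${\bf t}$. Let $\Theta_0$ be the determinant of the values at $\x_1,\ldots,\x_M$ of the monomials $\x^\beta$ of degree at most $u$. It is a nonzero integer divisible by $E$. We have $\det(f_k(\x_h))=\theta\Theta_0$, where $\theta\ne0$ is the determinant of the change of basis. As $u$ is bounded, $\theta$ lies in a finite set depending only on $F$ and $\epsilon$. Since $|f_k(\x_h)|\le\|f_k\|_{B,{\bf t}}$, it follows that
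$$E\le|\Theta_0|\ll\prod_k\|f_k\|_{B,{\bf t}}\le(B^\epsilon s_1\cdots s_n)^{Mu/(n+1)}.$$
Thus $\#\Sigma\ll B^{2\epsilon}s_1\cdots s_n$.

\emph{Case 2: $r<n$.} Let $f_1,\ldots,f_M$ be the basis given by Lemma \ref{weight} for $\overline{\bf t}$. Then $\Theta=\det(f_k(\x_h))$ is a nonzero element of $O_K$ divisible by $E$. The points $\x_h$ are rational, so for $f_k=\x^\beta\prod G_j^{\alpha_j}$ we have
$$|\sigma(f_k(\x_h))|\ll B^{\beta_1+\cdots+\beta_n}\prod_jt_{\sigma(j)}^{d\alpha_j}.$$
The geometric mean over $\sigma$ of the right side is $\|f_k\|_{B,\overline{\bf t}}$. Hence
$$E\le|N_{K/\Q}(\Theta)|^{1/g}\ll\prod_k\|f_k\|_{B,\overline{\bf t}}\le(B^\epsilon\,\overline s_{n-r+1}\cdots\overline s_n)^{Mu/(r+1)}.$$
Thus $\#\Sigma\ll B^{2\epsilon}\,\overline s_{n-r+1}\cdots\overline s_n$.

We conclude by (\ref{b1}) and (\ref{b2}), after summing over ${\bf t}$ and renaming $\epsilon$.
\end{proof}

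For part (c) we need a lower bound for $|F(\x)|$ with no exceptional set. Its proof uses the state polytope of Bayer and Morrison \cite{BM}.

\begin{lemma}\label{lower}
Under the hypothesis of part {\rm (c)}, there is $\eta>0$ such that $|F(\x)|\gg|\x|^\eta$ for all $\x\in\Z^n$ with $F(\x)\ne0$.
\end{lemma}

\begin{proof}
Let $Z\subset\P^{n-1}$ be an irreducible subvariety over $\overline\Q$. We prove, by induction on $\dim Z$, that such a bound holds for those $\x$ which represent a point of $Z$. Here $\eta$ and the constants may depend on $Z$. The assertion is clear if $\dim Z=0$ or $Z\subset\{F=0\}$. In the other cases it is enough to prove it outside a proper closed subset of $Z$. For this proof we enlarge $K$ so that $Z$ is defined over it.

Let $Z'\subset\P^{q-1}$ be the image of $Z$ under the finite morphism $(G_1:\cdots:G_q)$. Choose $u\ge1$ such that $Z'$ is cut out by the part $I_u$ of degree $u$ of its ideal. Let $M\ge2$ be the dimension of $\C[y_1,\ldots,y_q]_u/I_u$. For each basis $\mathcal B=\{{\bf y}^{\alpha_1},\ldots,{\bf y}^{\alpha_M}\}$ of this quotient consisting of monomials, put
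$$\theta(\mathcal B)=\frac{\alpha_1+\cdots+\alpha_M}{uM}\in\R_{\ge0}^q.$$
The coordinates of $\theta(\mathcal B)$ add up to $1$.

We claim that the points $\theta(\mathcal B)$ affinely span the hyperplane $\sum\theta_j=1$. If not, there is $\lambda\in\Z^q$, with coordinates not all equal, such that $\lambda\cdot\theta(\mathcal B)$ does not depend on $\mathcal B$. The bases $\mathcal B$ index the nonzero Pl\"ucker coordinates of the quotient. So for $\tau\in\C^*$, the substitution $y_j\mapsto\tau^{\lambda_j}y_j$ multiplies all these coordinates by the same factor. It therefore preserves $I_u$, and hence $Z'$.

Take a point of $Z'$ with no zero coordinate, and let $\tau$ tend to $0$ and to $\infty$. The two limits lie in $Z'$. The first is supported on the indices where $\lambda_j$ is least, and the second on those where $\lambda_j$ is greatest. These two sets are disjoint. Lifting the limits to $Z$, we find two points such that every $Q_j$ vanishes at one of them. This contradicts the hypothesis and proves the claim.

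Let $\theta$ be the average of the $\theta(\mathcal B)$. By the claim and compactness, there is $\kappa>0$ such that
\begin{equation}\label{strict}
\max_{\mathcal B}\theta(\mathcal B)\cdot{\bf c}\ge\theta\cdot{\bf c}+\kappa\bigl(\max_jc_j-\min_jc_j\bigr)\qquad({\bf c}\in\R^q).
\end{equation}
For $\x$ on $Z$ with $F(\x)\ne0$ and $\sigma:K\to\C$, define ${\bf c}_\sigma\in\R^q$ by
$$c_{\sigma,j}=\log\frac{|\x|^d}{|\sigma(G_j(\x))|}.$$
Then $\min_jc_{\sigma,j}=O(1)$.

Evaluate one fixed monomial basis at $(G_1(\x),\ldots,G_q(\x))$. This gives a vector in $O_K^M$, and the value of each monomial of degree $u$ is a fixed nonzero linear form in this vector. In particular, every conjugate of the vector has norm $\asymp|\x|^{du}$. We apply Theorem \ref{sst} to these linear forms. Outside a proper closed subset of $Z$, it gives
\begin{equation}\label{up}
\frac1{[K:\Q]}\sum_\sigma\max_{\mathcal B}\theta(\mathcal B)\cdot{\bf c}_\sigma\le\Bigl(1+\frac\kappa2\Bigr)d\log|\x|+O(1).
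\end{equation}
The norm of $G_j$ is a constant times a power of a primitive factor of $F$ that is irreducible over $\Q$. The value of this factor at $\x$ divides $F(\x)$. Hence, for every $j$,
$$\frac1{[K:\Q]}\sum_\sigma c_{\sigma,j}\ge d\log|\x|-d\log|F(\x)|-O(1).$$
Combining this with (\ref{strict}), the bound $\max_jc_{\sigma,j}\ge c_{\sigma,1}$ and (\ref{up}), we get
$$(1+\kappa)\bigl(\log|\x|-\log|F(\x)|\bigr)\le\Bigl(1+\frac\kappa2\Bigr)\log|\x|+O(1).$$
This is the required bound, with $\eta=\kappa/(2+2\kappa)$.
\end{proof}

\begin{proof}[{\bf Proof of Main Theorem}]
We may assume that $\epsilon<D/a-n$. We first estimate the volume of the cusps. For $\rho\ge2$, let $v(\rho)$ be the volume of $\{\rho/2<|\x|\le\rho,\ |F(\x)|\le1\}$. Dilate this set by a factor $\lambda\ge1$, and apply Theorem \ref{dav} and Lemma \ref{shell} with $m=\lambda^D$ and $X=\lambda\rho$. For every $\epsilon'>0$ we obtain
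$$v(\rho)\ll_{\epsilon'}\rho^{n-1}\lambda^{-1}+(\lambda\rho)^{\epsilon'}\Bigl(\rho^{n-D/a}+\lambda^{\frac{(n-1)D}{D-a}-n}\Bigr).$$
The last exponent is negative because $a<D/n$. Taking for $\lambda$ a large fixed power of $\rho$, and then $\epsilon'$ small, we find
\begin{equation}\label{vol}
v(\rho)\ll\rho^{n-D/a+\epsilon}.
\end{equation}
Summing over dyadic values of $\rho$ shows that $V_F<\infty$.

Put $T_0=m^{1/(D-a)}$ and $\rho_0=T_0m^{-1/D}$. Then $1\le\rho_0\le T_0$ and
\begin{equation}\label{T0}
m^{n/D}\rho_0^{\,n-D/a}=m^{1/a}T_0^{\,n-D/a}=T_0^{\,n-1}=m^{\frac{n-1}{D-a}}.
\end{equation}
By (\ref{vol}) and (\ref{T0}), the set $\{|\x|>T_0,\ |F(\x)|\le m\}$ has volume $O(T_0^{n-1+\epsilon})$. So Theorem \ref{dav} gives
\begin{equation}\label{core}
\#\{\x\in\Z^n:|\x|\le T_0,\ |F(\x)|\le m\}=V_Fm^{n/D}+O(T_0^{n-1+\epsilon}).
\end{equation}
This remains true if we omit the zeros of any fixed nonzero form.

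Next let $T\ge T_0$. We apply Lemma \ref{shell} with $X=2T_0,4T_0,\ldots$, up to $X\le2T$. Since $n-D/a<0$, it follows from (\ref{T0}) that
\begin{equation}\label{tail}
\#\{\x\in\Z^n:T_0<|\x|\le T,\ 0<|F(\x)|\le m\}\ll T_0^{n-1}T^\epsilon.
\end{equation}
Part (a) follows from (\ref{core}) and (\ref{tail}).

For (b) and (c), it is enough to find a nonzero form $R$ divisible by $F$ and a number $\eta>0$, both depending only on $F$, such that
\begin{equation}\label{poly}
|F(\x)|\gg|\x|^\eta\qquad(\x\in\Z^n,\ R(\x)\ne0).
\end{equation}
Indeed, every solution with $R(\x)\ne0$ then has $|\x|\ll m^{1/\eta}$, and the formula in (b) follows from (\ref{core}) and (\ref{tail}) after renaming $\epsilon$. Under the hypothesis of (c), Lemma \ref{lower} gives (\ref{poly}) with $R=F$. This proves (c).

In the general case we argue as in \cite{Q1,Q2}. Let $\x\in\Z^n$ with $F(\x)\ne0$, and put $t_j=|G_j(\x)|^{1/d}$ and $s_k=s_k({\bf t})$. Lemma \ref{rep}(i), with $Z=\P^{n-1}$, gives forms $P_1,\ldots,P_n$ with no common zero such that $|P_k(\x)|^{1/d}\ll s_k$. They can be chosen to depend only on the sets $\{j:t_j\le s_k\}$, so only finitely many systems occur.

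Apply Theorem C to each of these systems with the exponent $\epsilon_0=(D-na)/(2a)$. Let $R$ be the product of $F$ and the resulting forms $R_0$. If $R(\x)\ne0$, then $s_1\cdots s_n\gg|\x|^{-\epsilon_0}$ and $s_n\gg|\x|$. By (\ref{prod}) and Lemma \ref{rep}(ii),
$$|F(\x)|\gg(s_1\cdots s_n)^as_n^{D-na}\gg|\x|^{(D-na)/2}.$$
This is (\ref{poly}), and (b) follows.
\end{proof}

\end{document}
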